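# Beating Goemans–Williamson by $\epsilon$ Takes Time $\exp(N^{1/\mathrm{polylog}(1/\epsilon)})$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that approximating Max-Cut within $\alpha_{GW}+\epsilon$ is NP-hard under a reduction of size $n^{\mathrm{polylog}(1/\epsilon)}$. Hence, unless NP has subexponential algorithms, this ratio requires time $\exp(N^{1/\mathrm{polylog}(1/\epsilon)})$ on $N$-vertex graphs, for the Sum-of-Squares hierarchy and for every other algorithm. Under the same assumption, this answers in the negative a question of Barak, Raghavendra and Steurer, who asked for running time $\exp(N^{\mathrm{poly}(\epsilon)})$, as for Unique Games.

## 1 Introduction

How much time does it take to beat the basic semidefinite program for a constraint satisfaction problem? For predicates that support a pairwise independent distribution, Barak, Chan and Kothari [BCK15] gave a sharp answer within the Sum-of-Squares (SOS) hierarchy: every constant improvement needs linear degree.

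For Max-Cut the picture has been less clear. The Goemans–Williamson ratio $\alpha_{GW}\approx0.878$ [GW95] is optimal in polynomial time under the Unique Games Conjecture [KKMO07, MOO10], which was recently proved [OAI26a]. However, Unique Games with completeness $1-\epsilon$ can be solved in time $\exp(N^{\mathrm{poly}(\epsilon)})$ [ABS10]. The standard reduction for margin $\epsilon$ starts from such games, so it cannot give a stronger time lower bound. Barak, Raghavendra and Steurer [BRS11] accordingly asked whether Max-Cut has an $(\alpha_{GW}+\epsilon)$-approximation running in time $\exp(N^{\mathrm{poly}(\epsilon)})$.

We show that it does not, unless all of NP is subexponential.

### 1.1 Our results

Let $\mathsf A(t)=\frac2\pi\arcsin t$. Let $\rho\approx0.6892$ minimize $(1+\mathsf A(\rho))/(1+\rho)$, and put $a_*=\mathsf A(\rho)$. The minimum is $\alpha_{GW}$.

**Theorem 1.1 (Main Result).** There is an absolute constant $C_0$ such that for every small $\epsilon>0$ there is a deterministic reduction, running in time $O_\epsilon(n^{\log^{C_0}(1/\epsilon)})$, from 4-colorability of $n$-vertex graphs to weighted Max-Cut, with the following properties.

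1. If the graph is 4-colorable, some cut has weight at least $\frac{1+\rho}2-\epsilon$.
2. Otherwise every cut has weight at most $\frac{1+a_*}2+\epsilon$.

**Corollary 1.2.** Assume $\mathrm{NP}\not\subseteq\bigcap_{\delta>0}\mathrm{TIME}(2^{n^\delta})$. For all sufficiently small $\epsilon$, Max-Cut has no $(\alpha_{GW}+\epsilon)$-approximation in time $\exp(N^{1/\log^{C_0+1}(1/\epsilon)})$. In particular, there is no $c>0$ for which time $\exp(N^{\epsilon^c})$ suffices for all small $\epsilon$.

Indeed, such an algorithm would decide 4-colorability in time $\exp(n^{O(1/\log(1/\epsilon))})$.

**Remark 1.3.** We do not obtain an exponent independent of $\epsilon$. Also, the consequence for SOS is conditional, unlike the bound of [BCK15].

### 1.2 Related works

Linear-degree SOS lower bounds begin with Grigoriev [Gri01] and Schoenebeck [Sch08], and were extended in [Tul09, BCK15, KMOW17]. For Max-Cut, reductions of almost linear size give hardness $16/17$ [Hås01, TSSW00, MR10]. Algorithms between polynomial and exponential time are studied in [MT18, HST20].

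NP-hardness of $\alpha_{GW}+\epsilon$ follows from [OAI26a], and has a direct proof in [OAI26b]. Both reductions index vertices by long tuples of independent questions, and neither theorem bounds the exponent in terms of $\epsilon$.

We use several earlier ideas. Lemma 3.2 is a variant of the latent alphabet gadget of [OAI26a], built from the same quadratic map. Lemma 4.1 follows the decoding with advice of [KMS17, OAI26a], and combines it with the operator view of repetition from [DS14]. Reed–Muller codes as a substitute for product spaces come from the short code [BGH+15].

## 2 Overview of our proof

The usual test compares two long-code tables across a Unique Games edge, with noise added to the tables. Failures of the game cost something in the ratio, so the failure rate must tend to zero with $\epsilon$. We keep it at an absolute constant and make the failures part of the noise.

This loses nothing if two conditions hold. First, no vector solution may survive a step of the game better than the honest labeling does. An exactness property of our gadget ensures this. Second, a vector solution must spread its weight over $\mathrm{poly}(1/\epsilon)$ copies of the game that fail almost independently. Otherwise inner products fluctuate from edge to edge, and rounding profits from the convexity of $\mathsf A$.

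We call a copy of the game a *walker*. Independent walkers would cost $\mathrm{poly}(1/\epsilon)\log n$ bits. We instead arrange that a step is a low-degree polynomial map, and store the walkers as the evaluations of polynomials. This *pool* takes only $\mathrm{polylog}(1/\epsilon)\log n$ bits.

A cut may still concentrate on a few walkers. To prevent this, we place the walkers on a tree of depth $\log(1/\epsilon)$, where each label selects a child, and we occasionally replace children by fresh ones. A cut that cannot solve the parent's game can favor a child only because of its contents. The weight $W$ that it loses in a replacement and the weight $W'$ that it gains are then almost independent. Its value is at most about $\mathbb E\,\mathsf A(\rho'\sqrt{(1-W)(1-W')})$, where $\rho'$ is slightly larger than $\rho$. This function is concave in each variable because $\rho<1/\sqrt2$. Concentration is therefore penalized.

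The penalty at each depth pays for the gains at the next depth, even if the next depth is tested twice as often. Only the root is unpaid for, and it has weight $O(\epsilon)$.

## 3 Preliminaries

Vector spaces are over $\mathbb F_2$ and measures are uniform unless stated otherwise. For $f:\{\pm1\}^n\to\mathbb R$ put
$$\mathrm{Stab}_\theta(f)=\sum_S\theta^{|S|}\hat f(S)^2,\qquad \|f\|_*^2=\mathrm{Stab}_{3/4}(f),\qquad I_i(f)=\sum_{S\ni i}0.7^{|S|}\hat f(S)^2 .$$
Let $\mathrm{sgn}=\sum_r\alpha_rh_r$ be the orthonormal Hermite expansion, so that $\sum\alpha_r^2t^r=\mathsf A(t)$. For a real unit vector $u$, define
$$H_u(y)=\sum_S\alpha_{|S|}\sqrt{|S|!}\prod_{i\in S}u_iy_i .$$
Expand $(\sum u_iu_i')^r$ and bound the terms with a repeated index. For $\theta\le3/4$ and any set $R$ of coordinates, this gives
$$\sum_{S\subseteq R}\theta^{|S|}\hat H_u(S)\hat H_{u'}(S)=\mathsf A\Big(\theta\sum_{i\in R}u_iu_i'\Big)+O(\|u\|_4^4+\|u'\|_4^4).\tag{1}$$
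Given a partition of the coordinates into blocks $B$, let $m_B=\sum_{i\in B}u_i^2$. Call $S$ *colliding* if it has two elements in one block. In the same way,
$$\sum_{S\text{ colliding}}(3/4)^{|S|}\hat H_u(S)^2=O\Big(\sum_Bm_B^2\Big),\qquad\sum_{i\in B}I_i(H_u)=O(m_B).\tag{2}$$

The next three lemmas are proved in the appendices.

**Lemma 3.1 (Sharp Majority Is Stablest).** There are $\tau,c,C>0$ with the following property. Let $G:\{\pm1\}^n\to[-1,1]$ be odd, with all $I_i(G)\le\tau$. Write its vector of degree-one coefficients as $w=|w|u$, with $u$ a unit vector. Then
$$\mathrm{Stab}_\rho(G)\le a_*+C\|w\|_4^4-c\|G-H_u\|_*^2-c(1-\mathbb EG^2)^2 .$$

**Lemma 3.2 (Exact gadget).** For every $\eta>0$ there are $\epsilon_0\in(0,\eta]$ and $R$ with the following property. For every space $K$ there are a space $V\supseteq K$, a map $\mathrm{dec}:V\to K$, and a random vector $\nu\in V$ with dyadic probabilities, such that:

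1. $\mathrm{dec}(v+\kappa)=\mathrm{dec}(v)+\kappa$ for all $\kappa\in K$.
2. A linear map on $V$ that has rank at least $R$ on $K$ kills $\nu$ with probability at most $\eta$.
3. If $S\in V^*$ is nonzero on $K$, then $\Pr[S(\nu)=1]\ge\epsilon_0$. Equality holds if $S$ is in the Fourier support of $\chi\circ\mathrm{dec}$ for a nontrivial character $\chi$ of $K$.

A *triangular program* acts on a bit string split into layers $z_1,z_2,\dots$. It draws uniform bits $r$ and performs a sequence of updates $z_i\leftarrow z_i+p(z_1,\dots,z_{i-1},r)$. Its degree is the largest degree of the polynomial maps $p$.

**Definition 3.3.** Consider a tripartite system of equations $x_1+x_2+x_3=\mathrm{rhs}$, indexed by pairs $(z,e)\in\mathcal Z\times\mathcal E$, where $z$ is a bit string with four layers. For $j\in\{1,2,3\}$, a *$j$-move* replaces an equation by a uniform equation with the same $j$th variable. A $0$-move replaces it by a uniform equation. The system is *nice* if every move can be performed in two stages:

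- obtain $z'$ from $z$ by a triangular program of degree $O(1)$;
- obtain $e'$ from $e$ by a doubly stochastic kernel depending on $(z,z')$.

**Lemma 3.4 (Nice instances).** For each small $\zeta>0$, an $n$-vertex graph can be turned in time $O_\zeta(n^{O(\log1/\zeta)})$ into a nice system. Its value is at least $1-\zeta$ if the graph is 4-colorable, and at most $3/4$ otherwise. The strings $z$ and $r$ have length $O(\log n\log\frac1\zeta)$, and $|\mathcal E|\le(\log n)^{O_\zeta(1)}$.

## 4 Walkers and pools

### 4.1 One walker

Fix a nice system, a gadget and an integer $T$. A *walker* consists of $T$ equations and an affine map
$$P(x)=c+\sum_{t\le T}(A_{t,1}x_{t,1}+A_{t,2}x_{t,2}),\qquad c,A_{t,i}\in V,$$
on the product of their solution sets. Thus $P\in V\otimes\mathcal H$, where $\mathcal H$ is the space of affine functions on $\mathbb F_2^{2T}$. Position $t$ has type $0$, $1$, $2$ or $3$ if $A_t$ equals $(0,0)$, $(v,0)$, $(0,v)$ or $(v,v)$ respectively, with $v\neq0$. Other positions have no type.

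We use two Markov operators.

- $\mathsf C$ performs a $j$-move at each position of type $j$. For type 3 it adds $v(\mathrm{rhs}+\mathrm{rhs}')$ to $c$, so that $P$ remains the same function of the variables. This operator is a conditional expectation.
- $\mathsf R$ adds $\nu\otimes h$ to $P$, for uniform $h\in\mathcal H$. It is positive semidefinite.

The group $K$ acts by translating $c$, and commutes with both operators. For a function $h$ on walkers, let $\bar h$ be its sum over $K$-orbits. We need soundness even on very small sets of walkers.

**Lemma 4.1.** For every $\eta>0$ there are a gadget with $\epsilon_0\le\eta$ and a constant $c>0$ such that the following holds for all large $T$. If the system has value at most $3/4$, then every $h\ge0$ satisfies
$$|K|\,\langle h,\mathsf{CRC}h\rangle\le\eta\,\mathbb E\bar h^2+e^{-cT}\|\bar h\|_\infty^2 .$$

We use the Grassmann expansion theorem [KMS23] in the matrix form of [BKS19], as stated in [OAI26c].

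**Fact 4.2.** For every $\eta'>0$ there are $\alpha>0$ and $r$ such that the following holds when $\dim K$, and then $\dim\mathcal H$, are large enough. Let $E\subseteq K\otimes\mathcal H$ be nonempty. Suppose $\Pr[M+\kappa\otimes h\in E]\ge\eta'$ for uniform $M\in E$, $\kappa\in K\setminus\{0\}$ and $h\in\mathcal H$. Then $E$ has density at least $\alpha$ in a nonempty *slice*
$$\{M\in M_0+K'\otimes\mathcal H:\ Mq_i=t_i\text{ for }i\le r\},$$
where $K'\le K$ has codimension at most $r$ and $q_i\in\mathcal H^*$.

*Proof of Lemma 4.1.* Call a set *$L$-sparse* if it meets each $K$-orbit in at most $L$ points, and write $|E|$ for measure. We first show that, for any $\eta$ and $L$, a suitable gadget gives
$$\langle1_E,\mathsf R1_E\rangle\le\eta|E|+e^{-cT}\quad\text{for all $\mathsf C$-invariant $L$-sparse }E.\tag{3}$$
Suppose $E$ violates (3). Taking $c$ small makes the errors $e^{-\Omega(T)}$ below negligible compared with $|E|$.

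*Step 1: the repeated game.* Let $f\ge0$ be a function of an equation and a solution of it, and let $\bar f$ be its sum over solutions. Choose $j\in\{0,1,2,3\}$ uniformly. Let $o$ be the $j$th variable of a random equation, where $o$ is empty if $j=0$. For a value $b$ of $o$, let
$$Gf(j,o,b)=\mathbb E\Big[\sum_{x:\,x|_o=b}f(\cdot,x)\ \Big|\ j,o\Big],\qquad\|Gf\|^2=\mathbb E_{j,o}\sum_bGf(j,o,b)^2 .$$
Then $\|Gf\|^2\le\lambda\|\bar f\|^2$ for an absolute $\lambda<1$.

To see this, normalize $\|\bar f\|=1$, so that each $j$ contributes at most 1. If the term $j=0$ is close to 1, then $\bar f$ is close to the constant 1. So $f$ is close to a randomized choice of solutions. If the other three terms are also close to 1, the plurality values of the variables satisfy more than $3/4$ of the equations, a contradiction.

Applying this bound one coordinate at a time gives the factor $\lambda^t$ for $t$ independent equations.

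*Step 2: heavy coefficients.* Take the gadget with parameter $\eta/8$ and $\ell=\dim K$ large. View a character of $V\otimes\mathcal H$ as a map $S:V\to\mathcal H^*$. Its eigenvalue under $\mathsf R$ is $\Pr[S\nu=0]$. Let $\mathsf R_K$ be the same operator with $\nu$ uniform in $K$. Its eigenvalue is $2^{-\mathrm{rank}\,S|_K}$, so $\mathsf R\preceq\eta/8+2^R\mathsf R_K$.

Apply Fact 4.2 with $\eta'=\eta2^{-R-4}$. A *$K'$-fiber* fixes the equations and $P$ modulo $K'\otimes\mathcal H$. Call it *good* if it contains a slice in which $E$ has density at least $\alpha$.

Let $E_0$ be the part of $E$ that lies in no good fiber. Applying Fact 4.2 within each $K$-fiber gives $\langle1_{E_0},\mathsf R1_{E_0}\rangle\le\eta|E|/4$. Hence $|E\setminus E_0|\ge\eta|E|/4$. We may therefore fix $K'$ whose good fibers have measure at least $\gamma|E|$, where $\gamma=\eta2^{-r\ell}/4$.

The density of $E$ in a slice is a signed sum of at most $2^{r\ell}$ Fourier coefficients of $1_E$ on the fiber. The characters that are trivial on the constants $K'\otimes1$ contribute at most $L/|K'|\le\alpha/2$. So each good fiber has a character $S$, nontrivial on constants, whose coefficient has magnitude at least $\beta=\alpha2^{-r\ell-1}$. Fix one for each good fiber.

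If $\kappa$ is the first element of $K'$ with $S(\kappa\otimes1)=1$, then $S(\kappa\otimes\cdot)$ is evaluation at a solution of the $T$ equations. Call this solution the *point* of $S$.

*Step 3: decoding.* Split the positions into groups of a constant size $t$, discarding any remainder. A group is *clean* if $A$ vanishes on it modulo $K'$. Choose a uniform group $i$, a uniform pattern $j\in\{0,1,2,3\}^t$, and a uniform fiber in which $i$ is clean. The *subfiber* consists of the maps in the fiber that depend on group $i$ only through the variables $o$ selected by $j$.

The law of this fiber, and the law of a uniform point of the subfiber, have densities with respect to the uniform measure that are averages of $\lfloor T/t\rfloor$ independent bounded variables of mean 1. So both densities are bounded, and lie in $[1/2,2]$ outside a set of measure $e^{-\Omega(T)}$.

Condition on $i$, the equations outside group $i$, and $P$ modulo $K'\otimes\mathcal H$. The equations in group $i$ remain uniform. Define two functions.

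- $f_1$ is the indicator that the fiber is good and that the given solution on group $i$ agrees with the point of $S$.
- $f_2(j,o,b)$ counts the characters of the subfiber that are nontrivial on constants, have coefficient at least $\beta/2$ in magnitude, and have a point equal to $b$ on $o$.

By $\mathsf C$-invariance, $f_2$ depends on the equations of group $i$ only through $j$ and $o$.

On a good fiber, the conditional expectations of $1_E\cdot(-1)^S$ given the coefficients of single groups have variances that sum to at most 1. So, for all but a constant number of clean groups, passing to a subfiber changes the coefficient by less than $\beta/2$. Restricting $S$ projects its point. Together with Parseval's identity, this gives
$$\mathbb E\langle Gf_1,f_2\rangle\ge\frac{\gamma|E|}5,\qquad\mathbb E\|\bar f_1\|^2\le\frac{3|E|}\beta,\qquad\mathbb E\|f_2\|^2\le\frac{48|E|}{\beta^4}.$$
Neither $\beta$ nor $\gamma$ depends on $t$. For large $t$ this contradicts Step 1, which proves (3).

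*Step 4: functions.* For an arbitrary $L$-sparse $E$, the set $\{\mathsf C1_E\ge\delta\}$ is invariant and $L/\delta$-sparse, and has measure at most $|E|/\delta$. The rest of $\mathsf C1_E$ has squared norm at most $\delta|E|$. So (3) holds for $\mathsf{CRC}$ and all sparse sets, again with $\eta$ as small as we wish.

Now let $h$ have sparse support. Write $\langle h,\mathsf{CRC}h\rangle$ as an integral over pairs of level sets at heights $a\le a'$. If $a'\le a/\sqrt\eta$, apply (3) to the larger set. Otherwise use the measure of the smaller set. The result is $O(\sqrt\eta)\|h\|^2+e^{-\Omega(T)}\|h\|_\infty^2$.

Finally, split a general $h$ according to whether $h>\delta\bar h$. The first part has $1/\delta$-sparse support. The second has squared norm at most $\delta\,\mathbb E\bar h^2/|K|$. Since $|K|\|h\|^2\le\mathbb E\bar h^2$, the lemma follows. ∎

### 4.2 Many walkers

The *algebraic part* of a walker consists of $A$ and the strings $z$ of its equations. Its *private part* consists of $c$ and the indices $e$. Make $A$ the lowest layer. Then $\mathsf C$ and $\mathsf R$ act on the algebraic part by triangular programs with five layers, whose degree $d_0$ depends only on the gadget.

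A *pool* assigns an algebraic part to each $\sigma\in\mathbb F_2^m$, so that every bit of layer $i$ is a polynomial in $\sigma$ of degree at most $dd_0^i$. Here $d$ is a constant chosen below. A *user* $v$ has a pointer $\sigma_v\in\mathbb F_2^m$ and its own private part. These determine its walker.

We run $\mathsf C$ and $\mathsf R$ on the whole pool by replacing each random bit of the program with a uniform polynomial of degree at most $d$. Private parts are updated with private randomness. The degree bounds and the uniform measure are preserved. Once the polynomials that determine $\nu$ are fixed, $\mathsf R$ averages over a subgroup, so it is still positive semidefinite.

Let $\mathsf P$ repeat the following operation $t$ times. Choose the common zero set $Z$ of $d+1$ uniform affine functions. Add a uniform pool supported on $Z$, and resample the private parts of the users that point into $Z$. A given user is untouched with probability $s_0=(1-2^{-d-1})^t$. Put
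$$\mathsf U=\mathsf P\,\mathsf C^*\,\mathsf R\,\mathsf C\,\mathsf P,\qquad s_U=s_0^2(1-\epsilon_0).$$
This is a symmetric positive semidefinite Markov operator.

Write $K=\Sigma\oplus\mathbb F_2$. A function is *odd in $v$* if adding $(0,1)$ to $c_v$ negates it.

**Lemma 4.3.** For every $\eta>0$, the gadget, $t$ and $d$ can be chosen so that $s_U\ge1-\eta$ and the following hold for large $T$.

1. If the users in $J$ have affinely independent pointers, then $\mathsf U\preceq s_U^{|J|}$ on functions that are odd in every user of $J$.
2. Let the assignment $x$ violate a $\zeta$ fraction of the equations. Let $(a,\beta)$ and $(a',\beta')$ be the values of $\mathrm{dec}(P_v(x))$ before and after a step of $\mathsf U$. Then $\mathbb E[1_{a=a'}(-1)^{\beta+\beta'}]\ge s_U-O(T\zeta)$.
3. Suppose the system has value at most $3/4$ and the pointers are distinct. Let $h_a\ge0$, for $a\in\Sigma$, be functions such that translating $c_v$ by $(a',\beta)$ turns $h_a$ into $h_{a+a'}$. Then
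$$\sum_a\langle h_a,\mathsf Uh_a\rangle\le\eta\,\mathbb E\Big(\sum_ah_a\Big)^2+e^{-\Omega(T)}\Big\|\sum_ah_a\Big\|_\infty^2 .$$

*Proof.* (1) All factors of $\mathsf U$ preserve this space of functions. A touched user of $J$ annihilates it, so $\|\mathsf P\|\le s_0^{|J|}$. Each character in the space has components $S_v\in V^*$, for $v\in J$, that are nonzero on $K$. It survives $\mathsf R$ only if $S_v(\nu(\sigma_v))=0$ for all $v\in J$. These events are independent, so $\|\mathsf R\|\le(1-\epsilon_0)^{|J|}$.

(2) The quantity is the average, over characters $\chi$ with $\chi(0,1)=-1$, of the correlation of $\chi(\mathrm{dec}(P_v(x)))$ across the step. It is zero if $\mathsf P$ touches $v$. Moves between satisfied equations preserve $P_v(x)$. The operator $\mathsf R$ contributes exactly $1-\epsilon_0$, by Lemma 3.2(3).

(3) It suffices to prove the inequality of Lemma 4.1 for $\mathsf U$ and $h=h_0$. Let $\sigma=\sigma_v$, and let $\mathsf P_\sigma$ be $\mathsf P$ conditioned on avoiding $\sigma$. Then $\|\mathsf P-\mathsf P_\sigma\|\le2(1-s_0)$.

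Let $Z$ be the zero set of $d$ uniform affine functions that vanish at $\sigma$. Let $\mathsf E_Z$ average over the pools supported on $Z\setminus\{\sigma\}$ and over the private parts of the other users in $Z$. Give the private parts a group structure, so that $\mathsf E_Z$ and $\mathsf P_\sigma$ are diagonal in the character basis.

For a uniform affine $\ell$ with $\ell(\sigma)=0$, the set $Z'=Z\cap\{\ell=1\}$ has the law of one set used by $\mathsf P_\sigma$. A character killed by $\mathsf E_Z$ is killed by the averaging for $Z'$ with probability at least $1/2$. This is clear if it involves the private part of another user in $Z$. Otherwise, note that the pools supported on $Z\setminus\{\sigma\}$ are spanned by the products $\ell\,1_Z\,p$ of admissible degree. So the $\ell$ for which the character vanishes on all such products form a proper subspace.

Thus a character with eigenvalue $(1-q)^t$ under $\mathsf P_\sigma$ is killed by $\mathsf E_Z$ with probability at most $2q$. With $h_Z=\mathsf E_Z\mathsf P_\sigma h$, we get
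$$\mathbb E_Z\|\mathsf P_\sigma h-h_Z\|^2\le\|h\|^2/t .$$

The function $h_Z$ depends only on the walker of $v$ and on the data outside $Z$. Since $1_Z$ has degree at most $d$, these two are independent, and so are the random bits that drive them. Hence $\mathsf C$ and $\mathsf R$ act on $h_Z$ as tensor products. Apply the outside factor of $\mathsf C$, bound the outside factor of $\mathsf R$ by the identity, and use Lemma 4.1 for each value of the outside data. None of these averaging operations increases a norm of $\bar h$. Choosing $t$ large, and then $d$ large, completes the proof. ∎

## 5 The Max-Cut instance

The construction uses absolute constants $L,p_S,p_N,p,\eta$, fixed in Section 6. The last four are at most $0.01$. Put $b=L^3$ and $k=\lceil\log_2(1/\epsilon)\rceil$. Let $T$ and $m$ be sufficiently large constant multiples of $k$ and $k^2$, and let $\zeta=\epsilon/T$.

**Vertices.** Take the complete $b$-ary tree with nodes at depths $1,\dots,k$. A *state* $X$ consists of:

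- one pool for each depth;
- for each node, a pointer and a private part, which make it a user of the pool at its depth;
- for each node $v$ of depth less than $k$, a *routing map* $g_v:\Sigma\to[b]$.

An *address* $(a_1,\dots,a_k)\in\Sigma^k$ determines a path: $v_1$ is the root, and $v_{j+1}$ is child number $g_{v_j}(a_j)$ of $v_j$. The address *passes through* the nodes $v_j$ and the *slots* $(v_j,a_j)$.

A vertex is a pair $(X,y)$, with a *table* $y\in\{\pm1\}^{\Sigma^k}$, taken modulo two kinds of symmetry.

- Translate $c_v$ by $(a,\beta)\in K$. At the same time, shift the slots of $v$ by $a$ in both $g_v$ and $y$, and multiply the entries of $y$ passing through $v$ by $(-1)^\beta$.
- Permute the subtrees below a node and relabel its routing map accordingly, leaving $y$ unchanged.

**Edges.** There are three kinds of test, each with a survival probability $s$.

- $U_j$: apply $\mathsf U$ at depth $j$. Here $s=s_U$.
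- $S_j$: select each slot $(v,a)$ at depth $j$ with probability $p_S$. Resample $g_v(a)$ and the table entries passing through the slot. Here $s=1-p_S$.
- $N_j$: select each node at depth $j$ with probability $p_N$. Resample the data of all nodes in its subtree, and the table entries passing through it. The pools do not change. Here $s=1-p_N$.

Each test starts from a uniform $(X,y)$ and ends by applying independent noise of correlation $\rho/s\le0.7$ to the table. If the result is $(X',y')$, the edge joins $(X,y)$ to $(X',-y')$.

For $1\le j<k$, each of $U_j,S_j,N_{j+1}$ has weight $p2^{j-k}$. The test $U_k$ has the remaining weight, which is at least $1/2$.

**Size.** The pools and their random bits take $k\,T\,m^{O(1)}\log(1/\zeta)\log n=\mathrm{polylog}(1/\epsilon)\log n$ bits. Everything else takes $O_\epsilon(\log\log n)$ bits. Enumerating all outcomes gives the claimed running time.

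**Completeness.** Let $x$ satisfy a $1-\zeta$ fraction of the equations. Starting at the root, put $(a_j,\beta_j)=\mathrm{dec}(P_{v_j}(x))$ and follow the routing maps. Give $(X,y)$ the sign $y(a_1,\dots,a_k)(-1)^{\sum_j\beta_j}$. This respects both symmetries.

In $S_j$ and $N_j$, the selected entry survives with probability $s$. In $U_j$, the node $v_j$ is independent of the data at depth $j$, so Lemma 4.3(2) applies. Every test therefore has correlation at least $\rho-O(\epsilon)$, and the cut has weight at least $(1+\rho)/2-O(\epsilon)$.

## 6 Soundness

Assume that the system has value at most $3/4$. For a test with Markov operator $\mathcal A$, which takes $(X,y)$ to $(X',y')$, write $\mathrm{val}=\langle F,\mathcal AF\rangle$.

**Lemma 6.1 (Main Lemma).** Let $F(X,y)\in[-1,1]$ be odd in $y$ and invariant under the symmetries. The weighted average of $\mathrm{val}$ over all tests is at most $a_*+O(\epsilon)$.

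This proves Theorem 1.1. Each $\mathcal A$ is positive semidefinite and preserves parity in $y$. So a cut with odd part $F$ has weight at most $(1+\mathrm{val})/2$ in each test. It remains only to rescale $\epsilon$.

From now on, $c$ and $C$ are positive constants that do not depend on the constants of the construction. Terms $O(\epsilon)$ may depend on them. Quadratic forms in $F$ include an expectation over $X$.

### 6.1 Masses

Let $w(X)$ be the vector of degree-one coefficients of $F(X,\cdot)$. Let $J=\{i:I_i(F)\ge\tau\}$, and let $G$ be $F$ averaged over the entries in $J$. Let $u(X)$ be the normalized degree-one vector of $G$, or the constant unit vector if that vector is zero. Put $H=H_u$ and
$$\Delta=\mathbb E\big[\|F-H\|_*^2+\|u\|_4^4+1_{J\ne\emptyset}\big].$$
Lemma 3.1 gives $\mathrm{Stab}_\rho(F)\le a_*+C\Delta$.

The *mass* of a node or slot is the sum of $u_i^2$ over the addresses passing through it. Let $Q_j$ and $Q_j'$ be the expected sums of squared masses of the nodes and of the slots at depth $j$. Thus $Q_1=1$. Since $\mathbb E|w-\sqrt{2/\pi}\,u|^2\le C\Delta$, the masses computed from $w$ equal $2/\pi$ times these masses, up to total squared error $C\Delta$.

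The *blocks* of a test are the nodes at depth $j$ for $U_j$ and $N_j$, and the slots at depth $j$ for $S_j$. The test does not change the resulting partition of the addresses. Put
$$\mathrm{Col}(f)=C(1-s)\,\mathbb E\sum_{S\text{ colliding}}(3/4)^{|S|}\hat f(S)^2 .$$
For a vector-valued function $f(X)$, define its *excess*
$$\mathrm{Ex}(f)=s\,\mathbb E|f|^2-\mathbb E\sum_{i\text{ not resampled}}f_i(X)f_i(X').$$
The excess is a nonnegative form for $S_j$ and $N_j$. For $U_j$ it is nonnegative when each $f_i$ is odd in the depth-$j$ node of $i$, as is the case for $w$. We write $\mathrm{Ex}_{U_j}$ and $\mathrm{Ex}_{S_j}$ for the excess of $w$ in these tests.

**Lemma 6.2.** For $S_j$ and $N_j$ we have $0\preceq\mathcal A\preceq\mathrm{Stab}_\rho+\mathrm{Col}$. For $U_j$, the same bound holds up to $O(\epsilon)$ on invariant functions with $\mathbb E_yf(X,y)^2\le1$. Moreover,
$$\mathrm{val}(U_j)\le a_*+C\Delta+C\eta Q_j-c\,\mathrm{Ex}_{U_j}+O(\epsilon),\tag{4}$$
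$$\mathrm{val}(S_j)\le a_*+C\Delta+Cp_SQ_j'-c\,\mathrm{Ex}_{S_j}.\tag{5}$$

*Proof.* Expand in the table. A non-colliding set $S$ survives resampling with probability $s^{|S|}$, so it contributes at most $\rho^{|S|}\mathbb E\hat f(S)^2$.

For $U_j$, the coefficient of such a set is odd in $|S|$ users, and Lemma 4.3(1) gives the same bound. Here sets of size above $Ck$ contribute $O(\epsilon)$. By the choice of $m$, every $Ck$ pointers are affinely independent except with probability $\epsilon^2$.

For colliding sets, use $(\rho/s)^r\le\rho^r+C(1-s)(3/4)^r$. The slack in degree one is $(\rho/s)\mathrm{Ex}(w)$. Finally, $\mathrm{Col}(F)\le2\mathrm{Col}(H)+2\mathrm{Col}(F-H)$, and (2) applies. ∎

For a function $m$ on states, write $\mathrm{Dir}(m)=\frac12\mathbb E|m(X)-m(X')|^2$.

**Lemma 6.3 (Masses are stable).** Let $|f|\le1$, and let $m_B=|f_B|^2$, where $f_B$ is the restriction of $f$ to a block $B$. For $U_j$, take $f=w$ and use the slots at depth $j$ as blocks. Then
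$$\mathrm{Dir}(m)\le C\big((1-s)\,\mathbb E|m|^2+\mathrm{Ex}(f)\big).$$

*Proof.* Let $f_B'$ be $f_B(X')$, multiplied by an independent random sign if $B$ was resampled. The form $\mathcal D(f,f)=\frac12\mathbb E\sum_B|f_B-f'_B|^2$ equals $(1-s)\mathbb E|f|^2+\mathrm{Ex}(f)$. Put $g_B=m_Bf_B$ and $Y=\mathbb E\sum_B(m_B+m_B')|f_B-f_B'|^2$. Expanding gives
$$\mathcal D(g,f)=\tfrac14Y+\tfrac12\mathrm{Dir}(m),\qquad\mathrm{Ex}(g)\le\mathcal D(g,g)\le CY .$$
Cauchy–Schwarz for the form $\mathrm{Ex}$ gives $\mathcal D(g,f)\le(1-s)\mathbb E|m|^2+\sqrt{CY\,\mathrm{Ex}(f)}$. The lemma follows. ∎

### 6.2 Labels cannot be selected

**Lemma 6.4.** For small $\eta$, we have $\mathrm{val}(U_k)\le a_*-c\Delta+C\sqrt\eta\,Q_k+O(\epsilon)$.

*Proof.* Let $\kappa$ be large compared with the constant $C$ of Lemma 3.1. We may assume that $\tau\le1/(2\kappa)$. Define $\mu(S)=1$ if $S$ meets $J$, $\mu(\{i\})=\kappa w_i^2$ for $i\notin J$, and $\mu(S)=0$ otherwise. Let $F_1$ have coefficients $\mu(S)\hat F(S)$. Since $\mathcal A\succeq0$,
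$$\mathrm{val}\le\langle F-F_1,\mathcal A(F-F_1)\rangle+2\langle F_1,\mathcal AF\rangle .$$

If $J\ne\emptyset$, then $1-\mathbb EG^2\ge\tau$. Also $\|u\|_4^4\le C\sum_{i\notin J}w_i^4+C\|G-H\|_*^2$. Lemma 3.1 therefore gives
$$\mathrm{Stab}_\rho(F-F_1)\le\mathrm{Stab}_\rho(G)-\rho\kappa\,\mathbb E\sum_{i\notin J}w_i^4\le a_*-c\Delta .$$
By Lemma 6.2, the first term exceeds this by at most $C\eta(Q_k+\Delta)+O(\epsilon)$.

For the second term, $\mu(S)\le\sum_{i\in S}I_i/\tau$. So, with primes denoting values at $X'$,
$$\langle F_1,\mathcal AF\rangle\le\tau^{-1}\mathbb E\sum_iI_i\sqrt{I_iI_i'}\le\tau^{-1}\Big(\mathbb E\sum_iI_i^2\Big)^{1/2}\Big(\mathbb E\sum_iI_iI_i'\Big)^{1/2}.$$
For a node $v$ at depth $k$, let $I(v)$ be the total influence of the addresses through $v$. By (2), $\mathbb E\sum_vI(v)^2\le C(Q_k+\Delta)$, which bounds the first factor.

Apply Lemma 4.3(3) at each such node, with $h_a$ the total influence through the slot $(v,a)$. This gives $\mathbb E\sum_iI_iI_i'\le C\eta(Q_k+\Delta)+O(\epsilon^2)$, since $b^ke^{-\Omega(T)}\le\epsilon^2$. ∎

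At smaller depths, a cut could recognize a label from the routing map. The test $S_j$ makes this expensive.

**Lemma 6.5.** For every large constant $D$ there is $M=M(b,D)$ such that, if $p_S\le1/D$ and $\eta$ is small enough, then for $j<k$,
$$Q_j'\le M(\eta Q_j+\mathrm{Ex}_{U_j}+\Delta)+\frac{C}{Dp_S}\mathrm{Ex}_{S_j}+O(\epsilon).$$

*Proof.* Let $m$ be the vector of slot masses computed from $w$. Let $h_{v,a}$ be $m_{v,a}$ averaged over $g_v$.

For $f\ge0$ on $[b]^\Sigma$, hypercontractivity and Hölder's inequality give $\|f^{\le D}\|_2^2\le M\|f\|_1\|f\|_2$. Hence $\|f\|_2^2\le M^2(\mathbb Ef)^2+2\|f^{>D}\|_2^2$. Applying this to each $m_{v,a}$ as a function of $g_v$ yields
$$\mathbb E|m|^2\le M^2\,\mathbb E|h|^2+\frac{4}{Dp_S}\mathrm{Dir}_{S_j}(m).$$

The functions $h_{v,a}$ have the symmetry required in Lemma 4.3(3). Also, $U_j$ commutes with averaging over $g_v$. Therefore
$$\mathbb E|h|^2=\langle h,\mathsf Uh\rangle+\mathrm{Dir}_{U_j}(h)\le C\eta(Q_j+\Delta)+\mathrm{Dir}_{U_j}(m)+O(\epsilon).$$
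Bound both Dirichlet forms by Lemma 6.3. This puts $C(M^2\eta+1/D)\,\mathbb E|m|^2$ on the right side, and we absorb it on the left. Renaming $M$ gives the claim. ∎

### 6.3 Concentration is penalized

**Lemma 6.6.** If $L$ is large and $p_N$ is small, then for $j<k$,
$$\mathrm{val}(N_{j+1})\le a_*+C\Delta-c\,p_NQ_{j+1}+Cp_N\big(Q_j/L+Q_j'+\mathrm{Ex}_{S_j}/p_S\big).$$

*Proof.* Write $\delta=p_N$ and $\rho'=\rho/(1-\delta)$. Let $m$ be the vector of masses of the nodes at depth $j+1$. Let $W$ and $W'$ be the total mass of the selected nodes before and after resampling. Then $\mathbb EW=\delta$ and $\mathrm{Var}\,W=\delta(1-\delta)Q_{j+1}$.

Condition on the selected set and on all data that are not resampled. Then $W$ and $W'$ are independent and identically distributed. Let $\bar W$ be their conditional mean.

**Claim 6.7.** $\langle H,\mathcal AH\rangle\le a_*+C\Delta-c\,(\delta Q_{j+1}+\mathrm{Ex}(u))+C\,\mathrm{Var}\,\bar W$.

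*Proof.* Let $\gamma$ be the inner product of $u$ and $u'$ on the surviving addresses. Then $\gamma\le\bar\gamma:=\sqrt{(1-W)(1-W')}$. By (1), and since $\mathsf A'\ge2/\pi$,
$$\langle H,\mathcal AH\rangle\le\mathbb E\,\mathsf A(\rho'\bar\gamma)-c\,\mathbb E(\bar\gamma-\gamma)+C\Delta .$$
For $0<a\le0.7$ and $0<t\le1$,
$$\frac{d^2}{dt^2}\arcsin(a\sqrt t)=-\frac{a(1-2a^2t)}{4\,(t(1-a^2t))^{3/2}}\le-\frac a{200}.$$
Apply this concavity to $W$ and then to $W'$. The conditional expectation of $\mathsf A(\rho'\bar\gamma)$ is at most $\mathsf A(\rho'(1-\bar W))$ minus $c(1-\bar W)$ times the conditional variance of $W$.

Now expand around $\bar W=\delta$, and use $\Pr[\bar W>1/2]\le C\,\mathrm{Var}\,\bar W$. This gives
$$\mathbb E\,\mathsf A(\rho'\bar\gamma)\le a_*-c\,\mathrm{Var}\,W+C\,\mathrm{Var}\,\bar W .$$
Finally,
$$\mathrm{Ex}(u)=\tfrac12\mathbb E\big(\sqrt{1-W}-\sqrt{1-W'}\big)^2+\mathbb E(\bar\gamma-\gamma)\le\delta Q_{j+1}+\mathbb E(\bar\gamma-\gamma).$$
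The claim follows. ∎

**Claim 6.8.** $\mathrm{Var}\,\bar W\le(\delta+1/L)\,\mathrm{Dir}(m)+C\delta\,(Q_j/L+Q_j'+\mathrm{Ex}_{S_j}/p_S+\Delta)$.

*Proof.* The subtrees rooted at depth $j+1$ are independent. Let $m_v=\sum_Bm_v^B$ be the Efron–Stein decomposition with respect to them. Then
$$\mathbb E\bar W^2=\sum_B(1-\delta)^{|B|}\Big[\delta(1-\delta)\sum_{v\notin B}\|m_v^B\|^2+\delta^2\Big\|\sum_{v\notin B}m_v^B\Big\|^2\Big].$$
Since $\sum_vm_v=1$, the second term equals $\delta^2$ for $B=\emptyset$. For other $B$, its sum may be taken over $v\in B$ instead. By Cauchy–Schwarz and the inequality
$$\delta|B|(1-\delta)^{|B|}\le1-(1-\delta)^{|B|},\tag{6}$$
these other terms total at most $\delta\,\mathrm{Dir}(m)$.

For the first term, split each family of $L^3$ siblings at random into groups of size $L^2$. A set $B\not\ni v$ meets the group of $v$ with probability at most $|B|/L$. By (6), such sets contribute at most $\mathrm{Dir}(m)/L$.

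The remaining sets contribute at most $\delta\sum_v\|\mathsf E_vm_v\|^2$, where $\mathsf E_v$ averages over the subtrees in the group of $v$. Let $\mathsf E_g$ average over the routing maps at depth $j$. By the sibling symmetry, $\mathsf E_v\mathsf E_gm_v$ is the same for all members of a group. So it is at most $L^{-2}$ times the corresponding average of the parent's mass. Hence
$$\sum_v\|\mathsf E_vm_v\|^2\le Q_j/L+\sum_v\|m_v-\mathsf E_gm_v\|^2 .$$

We bound the last sum using the masses of $w$, at a cost of $C\Delta$. For a slot $\alpha$ at depth $j$, let $\tilde w_\alpha$ be $w_\alpha$ averaged over the routing values of all other slots at that depth. The Efron–Stein decomposition in these values gives
$$\mathbb E|w-\tilde w|^2\le\frac{\mathrm{Ex}_{S_j}}{p_S(1-p_S)}.$$
As a function of the routing values, $\tilde m_v=\sum_{\alpha\text{ routed to }v}|\tilde w_\alpha|^2$ is a sum of independent terms. So its variances, summed over $v$, total at most $\mathbb E\sum_\alpha|w_\alpha|^4\le C(Q_j'+\Delta)$.

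Truncating $\tilde m_v$ at 1 does not increase its variance. The truncation differs from $|w_v|^2$ by at most $2|w_v-\tilde w_v|$. This proves the claim. ∎

By Lemma 6.3, $\mathrm{Dir}(m)\le C(\delta Q_{j+1}+\mathrm{Ex}(u))$. When $\delta+1/L$ is small, the two claims give the bound of Lemma 6.6 for $H$.

To pass to $F$, use the nonnegative form $Y=\mathrm{Stab}_\rho+\mathrm{Col}-\mathcal A$. Both $Y$ and $\mathrm{Col}$ are at most $C\|\cdot\|_*^2$. So for any $\theta\in(0,1)$,
$$\mathrm{Col}(F)-Y(F)\le(1-\theta)\big(\mathrm{Col}(H)-Y(H)\big)+2\theta\,\mathrm{Col}(H)+C\Delta/\theta .$$
By (1), $\mathrm{Col}(H)-Y(H)=\langle H,\mathcal AH\rangle-a_*+O(\Delta)$. By (2), $\mathrm{Col}(H)\le C\delta Q_{j+1}$. Taking $\theta$ to be a small absolute constant finishes the proof. ∎

### 6.4 Proof of the Main Lemma

Choose $D$ and $L$ large. Then choose $p_S\ll\min(1/M,1/D)$, and $p_N\ll p_S$. Choose $p$ small, and choose $\eta$ last.

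Add (4), (5) and Lemma 6.6, and substitute Lemma 6.5 for $Q_j'$. Both excesses have negative total coefficient. We obtain
$$\mathrm{val}(U_j)+\mathrm{val}(S_j)+\mathrm{val}(N_{j+1})\le3a_*+C\Delta+c\,p_N\big(\tfrac14Q_j-Q_{j+1}\big)+O(\epsilon).$$
Multiply by $p2^{j-k}$ and sum over $j<k$. Each $Q_j$ with $1<j<k$ gets a negative coefficient. Adding Lemma 6.4, the weighted average of all tests is at most
$$a_*+(Cp-c/2)\,\Delta+(C\sqrt\eta-c\,p\,p_N/2)\,Q_k+2^{-k}Q_1+O(\epsilon).$$
Both parentheses are negative, and $2^{-k}Q_1\le\epsilon$. ∎

## A Constructing nice instances

We run a standard algebraic PCP and keep track of its randomness.

Let $\mathbb F\supseteq\mathbb F_4$ have size a large power of $\log n$. Identify the vertices with points of $I^h$, where $I\le\mathbb F$ is an additive subgroup of size about $\log n$ and $|\mathbb F|^h=\mathrm{poly}(n)$. For $a=(x,d)\in\mathbb F^{2h}$, let $E(a)$ be the low-degree extension of the indicator that $\{x,x+d\}$ is an edge.

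Extend a coloring $I^h\to\mathbb F_4$ to a polynomial $f$, and put $f_0(a)=f(x)$ and $f_1(a)=f(x+d)$. If the coloring is proper, there are polynomials $G_i$ of degree $O(h|I|)$ with
$$E\cdot\big((f_0+f_1)^3+1\big)=\sum_{i\le2h}G_i\prod_{t\in I}(a_i-t).\tag{7}$$
Conversely, (7) forces the differences along edges to lie in $\mathbb F_4^*$. An additive projection $\mathbb F\to\mathbb F_4$ then gives a proper coloring.

The proof contains $f$, the vector $\Phi=(f_0,f_1,G_1,\dots,G_{2h})$, and the restriction of $\Phi$ to each line $(b,\,a+\mathbb Fb)$. For uniform $(a,b)$, the verifier reads $f(x)$, $f(x+d)$, $\Phi(a)$ and the line. It checks their consistency, and checks (7) at $a$. The line-point test [FS95] and the Schwartz–Zippel lemma give an absolute soundness gap.

Encode each symbol by a good binary code. For each $(a,b)$, add private copies of the four codewords and a private assignment tester [Din07] for the check. Compare each copy with its original at a uniform position. The composed test uses $O(\log\log n)$ further random bits and retains an absolute gap.

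Pass to the projection game whose left question is a test and whose right question is one bit that the test reads. Choose the *kind* $\kappa\in\mathbb F_2^2$ of this bit uniformly: a bit of $f(x+\tau d)$ for uniform $\tau\in\mathbb F_2$, of $\Phi(a)$, of the line, or of the private proof.

Repeat the game $O(\log1/\zeta)$ times in parallel [DS14]. Apply Håstad's three-query test [Hås01] with noise $\zeta$, using three separate families of folded tables, with the first query in the right table. His analysis gives completeness $1-\zeta$ and soundness at most $3/4$.

The layers of $z$, over all repetitions, are $\kappa$, then $(\tau,b)$, then $d$, then $x$. All other random choices form $e$. Each queried variable has the form $(\pi(z),\phi(z,e))$, where the law of $\phi(z,\cdot)$ depends only on $\pi(z)$. So a move resamples $z$ uniformly given $\pi(z)$, and then applies a doubly stochastic kernel to $e$.

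Resampling a coordinate means adding fresh bits to it. A 0-move resamples everything. The 2-moves and 3-moves resample $(\kappa,\tau)$. A 1-move acts in each repetition according to the kind:

- for $f$: add $\tau d$ to $x$, resample $(\tau,b,d)$, and add the new $\tau d$ to $x$;
- for $\Phi$: resample $(\tau,b)$;
- for a line: resample $\tau$, and add $tb$ to $a$ for uniform $t\in\mathbb F$;
- for a private bit: resample $\tau$.

Multiplying each update by the indicator of its kind gives a triangular program of constant degree over $\mathbb F_2$. This proves Lemma 3.4. ∎

## B The exact gadget

Let $\mathbb F=\mathbb F_4$, and let $Q(x)=(x_2x_3,x_1x_3,x_1x_2)$ on $\mathbb F^3$. Then $Q(x+a)+Q(x)+Q(a)\in a^\perp$ and $a\cdot Q(a)=a_1a_2a_3$.

For a binary space $K$, let $\phi$ range over all $\mathbb F_2$-linear maps $\mathbb F^3\to K$. Put
$$K^+=\Big(\bigoplus_\phi\mathbb F^3\Big)\oplus K,\qquad\mathrm{dec}^+(x,y)=y+\sum_\phi\phi(Q(x_\phi)).$$
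For $a\neq0$, let $[\phi,a]\in K^+$ have $a$ in position $\phi$ and $\phi(Q(a))$ in $K$. Let $U_\phi$ be spanned by $\mathrm{im}\,\phi$ and all $[\phi',a]$ such that $\phi'=\phi$ on $a^\perp$. Adding an element of $U_\phi$ changes $\mathrm{dec}^+$ by an element of $\mathrm{im}\,\phi$.

**Claim B.1.** For all $r$ and $\delta>0$ there is $R$, independent of $K$, with the following property. If a linear map $\Lambda$ on $K^+$ has rank at least $R$ on $K$, then $\Pr_\phi[\dim\Lambda(U_\phi)\le r]\le\delta$.

*Proof.* Suppose not. For each $a$ and each restriction $\phi|_{a^\perp}$, fix a basis of the span of the corresponding vectors $\Lambda[\phi',a]$. Record the coordinates of $\Lambda[\phi,a]$ in these bases, for all 63 values of $a$. By pigeonhole, there is a set of maps $\phi$, of density depending only on $r$ and $\delta$, on which $\Lambda[\phi,a]$ is determined by $a$ and $\phi|_{a^\perp}$.

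Take $R$ vectors of $K$ that are independent under $\Lambda$. By the density Hales–Jewett theorem [FK91], applied in these coordinates, the set contains a family
$$\phi_z=\phi_0+\kappa\,\mathrm{Tr}(z\cdot\ ),\qquad z\in\mathbb F^3,\qquad\Lambda\kappa\ne0 .$$
Choose a functional $\chi$ with $\chi(\Lambda\kappa)=1$. For suitable vectors $\gamma(z)$ with $\gamma(0)=0$,
$$\chi\Lambda([\phi_z,a]+[\phi_0,a])=\mathrm{Tr}(z\cdot Q(a)+\gamma(z)\cdot a).$$
If $v=z+z'\ne0$, this value is the same for $z$ and $z'$ whenever $a\in\mathbb Fv$. Since $\mathrm{Tr}(t^2c)=\mathrm{Tr}(t\sqrt c)$, we get
$$(\gamma(z)+\gamma(z'))\cdot v=\sqrt{v_1v_2v_3}.$$

Taking $v$ on a coordinate axis shows that $\gamma_i$ does not depend on $z_i$. Taking $v=(1,t,0)$ and its permutations then shows that each $\gamma_i$ is $\mathbb F$-affine in each coordinate separately. Now take $z=(t,1,1)$ and $z'=0$. The left side is affine in $t$. The right side is $\sqrt t$, which is not affine on $\mathbb F_4$. ∎

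*Proof of Lemma 3.2.* We build a gadget of depth $h$ with $\epsilon_0=\frac12(63/64)^h$. At depth 0, take $V=K$, the identity map, and uniform $\nu$.

At depth $h+1$, take a gadget $(V_\phi,\mathrm{dec}_\phi,\nu_\phi)$ of depth $h$ for each $U_\phi$. Let $V$ be $K^+\oplus\bigoplus_\phi V_\phi$, with the two copies of each $U_\phi$ identified. Put
$$\mathrm{dec}(x,(v_\phi))=\mathrm{dec}^+\Big(x+\sum_\phi\mathrm{dec}_\phi(v_\phi)\Big),$$
and let $\nu=\nu_\phi$ for uniform $\phi$.

The map is well defined, and property 1 is immediate. Property 2, for any $h$ and $\eta$, follows from Claim B.1 by induction.

For property 3, a nonzero functional on $K$ is nonzero on $\mathrm{im}\,\phi$ for exactly a $63/64$ fraction of the maps $\phi$. For these $\phi$, every extension of it is nonzero on $U_\phi$. This gives the lower bound by induction. For the remaining $\phi$, the function $\chi\circ\mathrm{dec}^+$ is invariant under $U_\phi$, so all of its characters are trivial on $U_\phi$. Expanding it in characters gives equality by induction. ∎

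## C Sharp Majority Is Stablest

Put $z=\langle u,y\rangle$, $q=\|u\|_4^4$ and $H=H_u$. Let $\psi(t)=\mathbb E\,\mathrm{sgn}(\rho t+\sqrt{1-\rho^2}\,g)$ for a standard Gaussian $g$, whose density we call $\varphi$. Write $T_\theta$ for the noise operator on the cube. We will use repeatedly that $\sum_i\sin^2(tu_i)\ge2t^2/3$ for $|t|\le q^{-1/2}$.

### C.1 Thin slabs

For $\theta<1$, the operator $T_\theta e^{itz}T_\theta$ is a tensor product of $2\times2$ matrices of norm at most $1-c_\theta\sin^2(tu_i)$. The indicator of an interval $I$ of length $a\ge\sqrt q$ has a majorant whose Fourier transform is $O(a)$ and supported on $[-1/a,1/a]$. So for $\lambda<1$ and any function $r$,
$$\mathbb E[r^21_I(z)]\le C_\lambda\,a\,\mathrm{Stab}_{1/\lambda}(r).\tag{8}$$
Apply (8) with $\lambda=0.9$ to each homogeneous part of $r$ and to its square. Hypercontractivity and Hölder's inequality then give, for some absolute $p>2$,
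$$\mathbb E[|r|^p1_I(z)]\le Ca\,\mathrm{Stab}_{4/3}(r)^{p/2}.$$
Suppose $\mathrm{Stab}_{4/3}(r)\le\sigma^2$ and $\sqrt q\le\sigma\le1$. Summing over dyadic ranges of $|z|/\sigma$ gives
$$\mathbb E\,(|r|-|\psi(z)|)_+\le C\sigma^2 .\tag{9}$$
The region where $|z|$ or $|r|$ exceeds $M\sigma$ contributes $O(M^{2-p}\sigma^2+\sigma^p)$ to (9).

### C.2 Three approximations

**Claim C.1.** With $e=T_\rho H-\psi(z)$:

1. $\mathrm{Stab}_{1/\rho}(e)=O(q)$ and $\mathbb E[He]=O(q)$.
2. $\|\mathrm{sgn}\,z-H\|_*^2=O(q)$.
3. $\mathbb E|\psi(z)|\le a_*+O(q)$.

*Proof.* The substitution that turns $\mathrm{sgn}$ into $H$ turns $\psi$ into $T_\rho H$. It turns $e^{itg}$ into $g_t=e^{-t^2/2}\prod_i(1+itu_iy_i)$.

(1) Pair $e^{isz}$ or $g_s$ with $e^{itz}$ or $g_t$ in the bilinear form $\mathrm{Stab}_\theta$, with $\theta=1/\rho$. Compare the products one coordinate at a time. For $|\mathrm{Im}\,s|,|\mathrm{Im}\,t|\le1$, each of the four pairings equals
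$$e^{-(s^2+t^2)/2-\theta st}+O\big(q(|s|^4+|t|^4)\,e^{(\theta-1)(|s|^2+|t|^2)/2}\big).$$
Now $\psi(z)+1=\frac1{\pi i}\int_{\mathbb R-i}e^{-(\theta^2-1)t^2/2}e^{itz}\,\frac{dt}t$, and $\theta^2>\theta$, so the errors are integrable. Hence all pairings among $\psi(z)$ and $T_\rho H$ agree up to $O(q)$.

(2) Fix an even Schwartz probability density with Fourier support in $[-1,1]$, and let $\kappa$ be its rescaling to width $\sqrt q$. The function $f=\mathrm{sgn}-\psi$ is integrable, and
$$|f-f*\kappa|(z)\le C(1+|z|/\sqrt q)^{-2}+Cq .$$
By (8) and duality, this difference has $*$-norm $O(\sqrt q)$.

For real $|t|\le q^{-1/2}$, the coordinatewise comparison gives $\|e^{itz}-g_t\|_*^2\le Cqt^4e^{-ct^2}$. For all real $t$ we have $\|g_t\|_*\le e^{-ct^2}$ and $|1-\hat\kappa(t)|\le Cqt^2$. Integrating against $\hat f$ gives $\|f(z)-(H-T_\rho H)\|_*=O(\sqrt q)$. Combine this with part 1.

(3) The second derivative of $|\psi|$ is bounded below, so $|\psi|\le|\psi|*\kappa+Cq$. On the support of $\hat\kappa$ we have $|\mathbb Ee^{itz}-e^{-t^2/2}|\le Cqt^4e^{-ct^2}$. Since $1-|\psi|$ is integrable, the expectation of $(|\psi|*\kappa)(z)$ is $\mathbb E|\psi(g)|+O(q)=a_*+O(q)$. ∎

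### C.3 Proof of Lemma 3.1

Suppose that a sequence of functions $G$ violates the lemma with $\tau,c\to0$ and $C\to\infty$. We use the following consequence of the invariance principle [MOO10] and the robust form of Borell's theorem [MN15]. If balanced $[-1,1]$-valued functions have vanishing influences $I_i$ and $\mathrm{Stab}_\rho\ge a_*-o(1)$, then their degree-one weight tends to $2/\pi$.

Thus $|w|^2\to2/\pi$ and $q\to0$. Put $f=G-\mathrm{sgn}\,z$ and $E=\mathbb E|\psi(z)f|$. Then $E\le C(\mathbb E|z|-|w|)\to0$.

For any function $r$,
$$\mathbb E[fr]\le E+2\,\mathbb E\,(-r\,\mathrm{sgn}\,z-|\psi(z)|)_+,\tag{10}$$
where $-r\,\mathrm{sgn}\,z$ is read as $|r|$ when $z=0$. By (9) with $\sigma^2=E+q$, we get $\|f\|_*^2=O(E+q)$. Claim C.1(2) then gives $\|G-H\|_*^2=O(E+q)$.

By (8), $\mathbb E|f|\le C\sigma+CE/\sigma$. So also $(1-\mathbb EG^2)^2=O(E+q)$.

Expand $\mathrm{Stab}_\rho(G)$ around $H$, using (1), Claim C.1 and the identity $\mathbb E[G\psi(z)]=\mathbb E|\psi(z)|-E$. This gives
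$$\mathrm{Stab}_\rho(G)\le a_*-2E+\mathrm{Stab}_\rho(G-H)+O(q+\sqrt{qE}).\tag{11}$$
If $E=O(q)$ along a subsequence, we already have a contradiction. So assume $q=o(E)$, and put $\sigma=\sqrt E$. It suffices to prove
$$\mathrm{Stab}_\rho(G-H)\le(2\rho^2+o(1))E .\tag{12}$$

The degree-one part of $G-H$ is a multiple of $z$, of size $\mathbb E|zf|+o(\sigma)=o(\sigma)$. Degrees above $D$ contribute $O((4\rho/3)^DE)$. So fix $D$, let $f_D$ be the part of $f$ in degrees $3,\dots,D$, and put $N=\mathrm{Stab}_\rho(f_D)$. We apply (10) to $r=\sigma\tilde r=\rho^{-2}T_\rho f_D$.

*A local limit.* By (8), along a subsequence, $\sigma^{-1}$ times the law of $(z/\sigma,\tilde r)$ converges vaguely to a measure $\omega(ds,dx)$. This measure has uniformly bounded mass on unit strips in $s$.

Flip each $y_i$ independently with probability $\sigma^2$. Since $q=o(\sigma^2)$, this changes $z/\sigma$ by an asymptotically Gaussian amount of variance 4, uniformly over $y$ with $z=O(\sigma)$. Chebyshev's inequality and (8) control the remaining $y$. By (8), the change in $\tilde r$ is negligible on strips.

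So $\omega$ is invariant under Gaussian convolution in $s$. Being bounded on strips, it equals $ds\otimes\omega_0$. The tail bound after (9) now shows that the last term of (10) is
$$\sigma^2\Big(\frac1{\psi'(0)}\int x^2\,d\omega_0+o(1)\Big).$$

*The second moment.* Write $z=a+a^*$, where $a=\sum_iu_i\partial_i$ is the lowering operator. On polynomials of bounded degree, $[a,a^*]=1+O(\max_iu_i^2)$.

In an ultralimit we may therefore decompose $\tilde r=\sum h_i(z)r_{ij}$, where $z$ is a standard Gaussian and $r_{ij}\in\ker a$ has degree $j$. Here $i+j$ is odd and at least 3. The joint moments converge, and hence so does $\mathbb E[\tilde r^2e^{itz}]$. The bound $e^{-ct^2}$ from Section C.1 permits Fourier inversion against a nonnegative band-limited test function. This gives
$$\int x^2\,d\omega_0\le\varphi(0)\sum_j\Big\|\sum_ih_i(0)r_{ij}\Big\|^2 .$$

Let $\Theta=\sum_i\rho^ih_i(0)^2=(1-\rho^2)^{-1/2}$. Only even $i$ contribute, so either $j\ge3$, or $j=1$ and $i\ge2$. Also $\rho(\Theta-1)\le\rho^3\Theta$. By Cauchy–Schwarz, the sum over $j$ is at most $\rho^3\Theta\lim\mathrm{Stab}_{1/\rho}(\tilde r)$.

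Finally, $\psi'(0)=2\varphi(0)\rho\Theta$ and $\mathrm{Stab}_{1/\rho}(r)=\rho^{-4}N$. So (10) reads
$$\rho^{-2}N\le E+\tfrac12\rho^{-2}N+o(E).$$
Letting $D\to\infty$ gives (12). Then (11) yields $\mathrm{Stab}_\rho(G)\le a_*-(2-2\rho^2-o(1))E$, which contradicts the choice of the sequence. ∎
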